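\documentclass[12pt,a4paper,leqno]{article}
\usepackage{amscd,amsmath,amssymb}

\def\L{\Lambda}
\def\Z{\mathbb Z}
\def\P{\mathbb P}
\def\Sh{\mathrm{Sh}}
\def\Spec{\mathrm{Spec}\,}
\def\Ind{\mathrm{Ind}}
\def\Hom{\mathrm{Hom}}
\def\Aut{\mathrm{Aut}}
\def\cC{\mathcal C}
\def\cE{\mathcal E}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\cO{\mathcal O}
\def\ol{\overline}
\newcommand{\st}[1]{\par\medskip\noindent\textbf{#1}\ }
\newcommand{\sect}[1]{\par\vspace{1cm}\centerline{\textbf{#1}}\nopagebreak\vspace{0.5cm}}

\begin{document}

\centerline{\large\textbf{Kato's Hasse principles via Hilbert irreducibility}}

\vspace{1cm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We give a short proof of Jannsen's theorem that Kato's cohomological Hasse principle holds for function fields and smooth proper varieties of any dimension over a global field, with coefficients prime to the characteristic. The same argument covers Kato's conjecture over finite fields and its analogue over finitely generated fields, with the same coefficients. It uses no resolution of singularities, alterations, weights or Bloch--Kato conjecture. They are replaced by Hilbert's irreducibility theorem, applied to one extension of sheaves on the projective line.
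\end{abstract}

\sect{\S 0 Introduction}

The purpose of this paper is to simplify the proof of the Hasse principles conjectured by Kato \cite{Ka} and established by Jannsen \cite{Ja1}. Their model is the exact sequence
$$
0\to H^2(K,\L(1))\to\bigoplus_v H^2(K_v,\L(1))\to\L\to0,
$$
which describes the $n$-torsion of the Brauer group of a global field $K$ by means of the completions $K_v$. Here and throughout, $n$ is invertible in the ground field, $\L=\Z/n\Z$ and $\L(j)=\mu_n^{\otimes j}$.

Let $F$ be the function field of an integral, geometrically irreducible variety $V$ of dimension $d$ over the global field $K$, and let $F_v$ be the function field of $V\times_KK_v$. The first principle reads as follows.

\st{Theorem 0.1} Restriction defines an injective map
$$
H^{d+2}(F,\L(d+1))\longrightarrow\bigoplus_v H^{d+2}(F_v,\L(d+1)).
$$

The second principle concerns Kato's complexes $C^{i,j}(X)$ of a variety $X$. Their term in homological degree $a$ is
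$$
\bigoplus_{x\in X_a}H^{i+a}(k(x),\L(j+a)),
$$
where $X_a$ is the set of points of dimension $a$, and the differentials are built from residue maps. Up to signs, they are rows of the niveau spectral sequence of Bloch and Ogus; see \cite{BO} and \cite{JSS}.

\st{Theorem 0.2} For a connected smooth proper variety $X$ over a global field $K$ there is an exact sequence of complexes
$$
0\to C^{2,1}(X)\to\bigoplus_v C^{2,1}(X\times_KK_v)\to C'(X)\to0
$$
in which $H_0(C'(X))\cong\L$ and $H_a(C'(X))=0$ for $a>0$. Thus the restriction map is bijective on $H_a$ for $a>0$, and injective with cokernel $\L$ on $H_0$.

\medskip
Kato treated dimension one. The general statements are Theorems 0.1, 0.5 and 4.8 of \cite{Ja1}. The proof there applies Deligne's theory of weights to good compactifications, which come from Hironaka's resolution or from Gabber's alterations. It compares $C'(X)$ with a weight homology constructed by the method of Gillet and Soul\'e, and passes from $\mathbb Q_\ell/\Z_\ell$ to finite coefficients by the theorem of Rost and Voevodsky. Kerz and Saito \cite{KSa} found another way to compute Kato homology, which also rests on weights, alterations and the Rost--Voevodsky theorem. We use none of these results, and work with finite coefficients from the start.

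As in \cite{Ja1}, the homology of $C'(X)$ is obtained from a complex of Galois coinvariants, which makes sense over other fields.

\st{Theorem 0.3} Let $K$ be a finite field or a countable Hilbertian field, let $X$ be connected, smooth and proper over $K$, and put $\ol C(X)=C^{0,0}(X\times_K\ol K)_{G_K}$. Then $H_0(\ol C(X))\cong\L$, and $H_a(\ol C(X))=0$ for $a>0$.

\medskip
This includes all finitely generated fields, for which see \cite{KSa} and \cite[Theorem 0.7]{Ja1}. For finite $K$ the Hochschild--Serre spectral sequence gives $\ol C(X)=C^{1,0}(X)$, and we recover Kato's conjecture over finite fields. We do not treat coefficients divisible by the characteristic, for which \cite{Ja1} has conditional results.

\medskip
The idea is the following. By Poitou--Tate duality, everything depends on the Galois modules $M=H^d(F\otimes_K\ol K,\L(d))$. We regard an element of $F$ as a map to $\P^1$ and remove the fibre over a variable point $T$. This enlarges $M$ to a Galois module $E$ over $K(T)$. When $T$ is specialized, $E$ retracts onto $M$, because the closed fibres are already missing from $\Spec F$. By Hilbert's theorem, therefore, nothing is lost in passing from $M$ to $E$ (\S1). On the other hand, the coinvariants of $E$ under the geometric monodromy are the sum of the local analogues of $M$ at the points of $\P^1$ (\S2). So the problem becomes local. Repeating this with all elements of $F$ leads to a valuation ring, where the module is $0$ or $\L$ (\S3). Repeating it with finitely many leads to the local rings of $X$, where smoothness can be used (\S4). We need only the basic theorems of \cite{SGA4} and the theorems of Hilbert, Chebotarev and Jarden recalled in \S1.

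The final reduction in \S5, including the comparison of Henselizations with completions, is due to Jannsen \cite{Ja1}, \cite{Ja2}; we include proofs. The other arguments have the following antecedents. Hilbert irreducibility is a basic tool in Wiesend's class field theory (see \cite{KSc}), and is combined with compactness in \cite{Dr}. The use of the monodromy of a moving divisor was suggested by Schnell's theorem on tube classes \cite{Sch}. Corollary 3.3 is akin to the patching sequences of Harbater, Hartmann and Krashen \cite{HHK}.

\medskip
We may and do assume that $n$ is a power of a prime $\ell$. Modules over a profinite group are discrete $\L$-modules, and $M^\vee=\Hom(M,\L)$ is the compact dual. Sheaves are \'etale sheaves of $\L$-modules, and $\cH^i$ denotes cohomology sheaves. A variety is a separated scheme of finite type over a field $k$. A bar denotes base change to an algebraic closure $\ol k$, and $G_k=\Aut(\ol k/k)$. For a point $s$ we write $G_s=G_{k(s)}$, and $\dim s$ is the dimension of its closure.

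\sect{\S 1 Locally trivial classes over Hilbertian fields}

\st{Definition 1.1} For a module $M$ over a profinite group $G$, let $\Sh(G,M)$ be the group of continuous classes in $H^1(G,M^\vee)$ which vanish on $\ol{\langle\sigma\rangle}$ for every $\sigma\in G$.

\medskip
This group is contravariant in $G$ and in $M$. A cocycle $c$ is a coboundary on $\ol{\langle\sigma\rangle}$ if and only if $c_\sigma\in(\sigma-1)M^\vee$, that is, if and only if
$$
c_\sigma(m)=0\quad\mbox{for all $m\in M$ with $\sigma m=m$.}\leqno(1.2)
$$
By compactness, $H^1(G,M^\vee)=\varprojlim H^1(G,B^\vee)$, where $B$ runs through the finite submodules of $M$. Hence $\Sh(G,M)=\varprojlim\Sh(G,B)$.

\st{Lemma 1.3} (a) In Definition 1.1 it suffices to consider a dense set of $\sigma$.

(b) If $B$ is finite, then $\Sh(G,B)$ is finite. If $H\to G$ is a homomorphism and both groups have the same image in $\Aut(B)$, then $\Sh(G,B)\cong\Sh(H,B)$.

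(c) For $H\subset G$ open, $\Sh(G,\Ind_H^GM)\cong\Sh(H,M)$, functorially in the $H$-module $M$. In particular, $\Sh(G,\Ind_H^G\L)=0$.

\st{Proof} (a) For a finite module, condition (1.2) is locally constant in $\sigma$.

(b) Let $\Gamma$ be the image of $G$ in $\Aut(B)$. On the kernel of $G\to\Gamma$, a cocycle satisfying (1.2) for all $\sigma$ is zero. So it is inflated from $\Gamma$, and $\Sh(G,B)=\Sh(\Gamma,B)$.

(c) Under Shapiro's isomorphism, restriction to a procyclic subgroup $C$ corresponds to restriction to the groups $H\cap gCg^{-1}$. These are all the procyclic subgroups of $H$. Finally, $\Sh(H,\L)=0$ by (1.2).

\medskip
For a field $k$ we write $\Pi=G_{k(T)}$ and $\ol\Pi=G_{\ol k(T)}$, so that $\Pi/\ol\Pi=G_k$. For a closed point $t\in\P^1_k$, the symbol $D_t\subset\Pi$ denotes any of the decomposition groups at $t$.

If $k$ is Hilbertian, then for each finite quotient of $\Pi$ there are infinitely many $t\in k$ such that $D_t$ maps onto it. Number fields are Hilbertian, as is $k(T)$ for every $k$, and the property passes to finite and to purely inseparable extensions \cite[Chapters 12 and 13]{FJ}. We also use Jarden's theorem \cite[18.5.6 and 18.6.1]{FJ}: if $k$ is countable and Hilbertian, then for all $\sigma\in G_k$ outside a set of measure zero one has $\ol{\langle\sigma\rangle}\cong\hat\Z$, and the fixed field $k_\sigma\subset\ol k$ is PAC. The latter means that rational points are dense on each geometrically integral variety. It is inherited by algebraic extensions \cite[11.2.5]{FJ}.

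Consider the following property of a field $k$.

\medskip\noindent
\textbf{(C)} For every finite set $\Sigma$ of closed points of $\P^1_k$, the union of all $D_t$ with $t\notin\Sigma$ is dense in $\Pi$.

\medskip\noindent
Hilbertian fields have property (C), and so do finite fields, by Chebotarev's theorem. The usual field crossing argument gives further examples.

\st{Lemma 1.4} If $k$ is countable and Hilbertian, then $k_\sigma$ has property (C) for a dense set of $\sigma\in G_k$.

\st{Proof} Take $\sigma$ as in Jarden's theorem and replace $k$ by $k_\sigma$. Let $\tau U$ be a coset of an open normal subgroup of $\Pi$. We can choose $\tau$ so that it maps to $\sigma^j$ for an integer $j>0$. The subgroup $H=\ol{\langle\tau\rangle}(U\cap\ol\Pi)$ is open, and its elements above $\sigma^j$ lie in $\tau U$, because $\hat\Z$ is torsion-free. Now $H$ is the absolute Galois group of the function field of a smooth geometrically integral curve over the fixed field of $\sigma^j$. This curve has a rational point not lying over $\Sigma$. A decomposition group of that point in $H$ maps onto $\ol{\langle\sigma^j\rangle}$, hence meets $\tau U$.

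\st{Definition 1.5} Let $0\to M\to E\to N\to0$ be an exact sequence of $\Pi$-modules, with $\ol\Pi$ acting trivially on $M$. We call it \emph{pointwise split} if the following holds for each finite submodule $E_0\subset E$. For all but finitely many closed points $t$ and every $D_t$, there is a $D_t$-linear map $r:E_0\to M$ which is the identity on $E_0\cap M$.

\medskip
This property is preserved when $k$ is replaced by an algebraic extension.

\st{Proposition 1.6} Let $0\to M\to E\to N\to0$ be pointwise split.

(a) Assume that $k$ has property (C) and that $\Sh(\Pi,N)=0$. Then the maps $M_{G_k}\to E_\Pi$ and $\Sh(\Pi,E)\to\Sh(\Pi,M)$ are injective.

(b) Assume that $k$ is countable and Hilbertian, and that $\Sh(G_{k'(T)},N)=0$ for all algebraic extensions $k'/k$. Then $\Sh(G_k,E_{\ol\Pi})\to\Sh(G_k,M)$ is surjective.

\st{Proof} (a) There is an exact sequence
$$
(E_\Pi)^\vee\to(M_{G_k})^\vee\to H^1(\Pi,N^\vee)\to H^1(\Pi,E^\vee)\to H^1(\Pi,M^\vee).
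$$
So it suffices to show that a class in $H^1(\Pi,N^\vee)$ whose image is in $\Sh(\Pi,E)$ belongs to $\Sh(\Pi,N)=0$. Let $b$ be a cocycle in such a class, and let $\tau\in\Pi$ fix $\nu\in N$. Choose $y\in E$ above $\nu$ and a finite submodule $E_0$ containing $y$. By (C) we find a group $D_t$ for which $r$ exists, and an element $\tau'\in D_t$ so close to $\tau$ that $\tau'\nu=\nu$ and $b_{\tau'}(\nu)=b_\tau(\nu)$. Then $\tau'y-y$ lies in $E_0\cap M$ and is fixed by $r$. This means that $\tau'$ fixes the lift $y-r(y)$ of $\nu$. Now (1.2) for $E$ gives $b_{\tau'}(\nu)=0$, so $b$ satisfies (1.2).

(b) Let $c\in\Sh(G_k,M)$. We first extend its inflation to a class $\tilde c\in\Sh(\Pi,E)$. Given a finite submodule $E_0$, choose $t$ such that $r$ exists and $D_t$ has the same image as $\Pi$ in $\Aut(E_0)$. By Lemma 1.3 (b), the class
$$
r^*c\in\Sh(D_t,E_0)=\Sh(\Pi,E_0)
$$
has the same image as $c$ in $\Sh(D_t,E_0\cap M)=\Sh(\Pi,E_0\cap M)$. The classes in $\Sh(\Pi,E_0)$ with this property thus form a non-empty finite set. We take $\tilde c$ in the inverse limit of these sets.

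Let $\sigma$ be as in Lemma 1.4, and let $\Pi_\sigma=G_{k_\sigma(T)}$ be the preimage of $\ol{\langle\sigma\rangle}$ in $\Pi$. Since $c$ vanishes on $\ol{\langle\sigma\rangle}$, part (a) over $k_\sigma$ shows that $\tilde c$ vanishes on $\Pi_\sigma$. In particular it vanishes on $\ol\Pi$, so it is inflated from a class $c'\in H^1(G_k,(E_{\ol\Pi})^\vee)$. As inflation is injective on $H^1$, the class $c'$ maps to $c$ and vanishes on all these $\ol{\langle\sigma\rangle}$. By Lemma 1.3 (a) it lies in $\Sh(G_k,E_{\ol\Pi})$.

\sect{\S 2 An extension of sheaves on the projective line}

Let $K$ be any field, let $F$ be a finitely generated extension of transcendence degree $d$, and let $f:\Spec F\to S$ be a $K$-morphism to a variety. Put
$$
Q=Q(F/S)=Rf_*\L(d)[d].
$$
Artin's theorem \cite[XIV 3.1]{SGA4} says that, for an affine morphism of varieties with source of dimension $d$, the $i$-th direct image of a torsion sheaf vanishes at points of dimension $>d-i$. Passing to the limit over affine models of $F$, we get
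$$
(\cH^{-p}Q)_{\ol s}=0\qquad\mbox{for }\dim s>p.\leqno(2.1)
$$
For $p=\dim s$ and $e=d-p$ we define the $G_s$-module
$$
M(F,s)=(\cH^{-p}Q)_{\ol s}(-p)=H^e(\Spec F\times_SS_{(\ol s)},\L(e)),\leqno(2.2)
$$
where $S_{(\ol s)}$ is the strict Henselization. For $S=\Spec K$ this is $H^d(F\otimes_K\ol K,\L(d))$.

Let $\pi:S'=S\times\P^1\to S$ be the projection, let $f':\Spec F\to S'$ be any lifting of $f$, and put $Q'=Q(F/S')$. The hypercohomology spectral sequence for $Q=R\pi_*Q'$ has an edge map and a differential
$$
\cH^{-p}Q\stackrel{\rho}{\longrightarrow}\pi_*\cH^{-p}Q'\stackrel{\delta}{\longrightarrow}R^2\pi_*\cH^{-p-1}Q',\leqno(2.3)
$$
both functorial in the complex $Q'$.

Fix $s\in S_p$ and put $k=k(s)$. Let $P=\P^1_k$ be the fibre over $s$, with generic point $\eta$. For every sheaf $\cE$ on $P$ one has $H^2(\ol P,\cE(1))=(\cE_{\ol\eta})_{\ol\Pi}$. By (2.1), the sheaf $\cH^{-p}Q'$ vanishes at $\eta$, so on $P$ it is a sum of skyscraper sheaves. By proper base change, the stalk of (2.3) at $\ol s$, twisted by $-p$, is therefore
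$$
M\stackrel{\rho}{\longrightarrow}M'\stackrel{\delta}{\longrightarrow}N_{\ol\Pi},\leqno(2.4)
$$
where
$$
M=M(F,s),\qquad M'=\bigoplus_{t\in P(\ol k)}M(F,t),\qquad N=M(F,\eta).
$$
The components of $\rho$ are the restriction maps between the groups (2.2). The following is the main construction of this paper.

\st{Theorem 2.5} There are a pointwise split exact sequence $0\to M\to E\to N\to0$ and a $G_k$-isomorphism $M'\cong E_{\ol\Pi}$ which identifies (2.4), up to signs, with the induced sequence $M\to E_{\ol\Pi}\to N_{\ol\Pi}$.

\st{Proof} Let $\cG$ be the restriction of $Q'(-p)[-p]$ to $P$, and let $q:P\to\Spec k$ be the structural map. By (2.1) and proper base change, $\cG$ and $Rq_*\cG$ are concentrated in degrees $\le0$, and
$$
H^0(\ol P,\cG)=M,\qquad H^0(\ol P,\cH^0\cG)=M',\qquad(\cH^{-1}\cG)_{\ol\eta}=N(1).
$$
The functor $q^*(1)[2]$ is right adjoint to $Rq_*$ \cite[XVIII 3.2.5]{SGA4}. So the truncation map $Rq_*\cG\to M$ gives a morphism
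$$
\phi:\cG\longrightarrow q^*M(1)[2]
$$
which induces the identity of $M$ on $H^0(\ol P,-)$. We need the following property of $\phi$.

\st{Lemma 2.6} For all but finitely many closed points $i:t\hookrightarrow P$, the morphism $i^*\phi$ is zero in the derived category of $t$.

\st{Proof} Let $A=\cO_{S,s}$. For each $t\neq\infty$, lift its minimal polynomial to a monic polynomial over $A$. This defines a divisor $Z_t\subset\P^1_A$, finite over $A$, with closed fibre $t$. These divisors are pairwise disjoint, so at most one of them meets the image of $f'$. Let $Z$ be any of the others. Its class in $H^2_Z(\P^1_A,\L(1))$ is a morphism $\L_Z\to\L(1)[2]$. The induced morphism $Q'\otimes\L_Z\to Q'(1)[2]$ on $\P^1_A$ is zero by adjunction, since its target is a direct image under $f'$ and its source is killed by $f'^*$. Restricting to $P$, we see that the upper map is zero in the commutative square
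$$
\begin{CD}
i_*i^*\cG @>>> \cG(1)[2]\\
@V{i_*i^*\phi}VV @VVV\\
i_*i^*q^*M(1)[2] @>>> q^*M(2)[4],
\end{CD}
$$
whose rows are given by the class of $t$. The lower map is adjoint to the purity isomorphism $i^*q^*M(1)[2]\cong Ri^!q^*M(2)[4]$, which holds because $q^*M$ is a union of finite locally constant sheaves. Hence $i^*\phi=0$.

\medskip
We return to the proof of Theorem 2.5. Complete $\phi$ to a distinguished triangle
$$
q^*M(1)[1]\to\cC\to\cG\stackrel{\phi}{\to}q^*M(1)[2],
$$
and put $\cE=\cH^{-1}\cC(-1)$ and $E=\cE_{\ol\eta}$. A section of $q^*M(1)$ on a connected \'etale $P$-scheme is zero if it is zero at one point. So the lemma gives $\cH^{-2}\phi=0$, and we obtain an exact sequence
$$
0\to q^*M\to\cE\to\cH^{-1}\cG(-1)\to0
$$
with generic stalk $0\to M\to E\to N\to0$. At almost all $t$ the triangle splits, which gives a $G_t$-linear retraction $\cE_{\ol t}\to M$. A finite submodule $E_0\subset E$ spreads out to a locally constant sheaf $\cE_0$ on a dense open subset of $P$, with a map to $\cE$ extending the inclusion of $q^*(E_0\cap M)$. For almost all $t$ the composition $E_0\cong(\cE_0)_{\ol t}\to\cE_{\ol t}\to M$ is then a map $r$ as in Definition 1.5.

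The complex $\cC$ lies in degrees $\le0$, and $\cH^0\cC=\cH^0\cG$. We have $H^0(\ol P,\cC)=H^1(\ol P,\cC)=0$, because $H^0(\ol P,\phi)$ is bijective and $H^1(\ol P,q^*M(1))=0=H^1(\ol P,\cG)$. So the boundary map
$$
M'=H^0(\ol P,\cH^0\cC)\longrightarrow H^1(\ol P,\tau_{<0}\cC)=H^2(\ol P,\cE(1))=E_{\ol\Pi}
$$
is an isomorphism. By functoriality for $\cC\to\cG$, its composition with $E_{\ol\Pi}\to N_{\ol\Pi}$ is $\pm\delta$. Finally, $q^*M(1)[1]\to\cC$ factors through $\tau_{<0}\cC$, which yields a morphism of triangles
$$
\begin{CD}
q^*M(1)[1] @>>> \cC @>>> \cG @>{\phi}>> q^*M(1)[2]\\
@VVV @| @VVV @VVV\\
\tau_{<0}\cC @>>> \cC @>>> \cH^0\cG @>>> (\tau_{<0}\cC)[1].
\end{CD}
$$
The third vertical map is the identity on $\cH^0$, so it is the truncation map. Applying $H^0(\ol P,-)$ to the right square identifies $\rho$ with $M\to E_{\ol\Pi}$.

\sect{\S 3 A vanishing theorem, and an exact sequence of coinvariants}

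We keep the notation of \S2.

\st{Theorem 3.1} Let $K$ be countable, and let $k$ be a Hilbertian algebraic extension of $k(s)$. Then $\Sh(G_k,M(F,s))=0$.

\st{Proof} We use induction on $e=d-\dim s$, for all $S$, $s$ and $k$ at once. For $e<0$ the module is zero. Put $G=G_k$ and $M=M(F,s)$. Enumerate $F=\{u_1,u_2,\ldots\}$, and map $\Spec F$ to $S^{(i)}=S\times(\P^1)^i$ by $(f,u_1,\ldots,u_i)$. An element $x\in\P^1(\ol k)^i$ is a geometric point of $S^{(i)}$ above $\ol s$, with the same dimension as $s$. Let $G(x)\subset G$ be its stabilizer, which is open, and put
$$
I_x=\Ind_{G(x)}^GM(F,x).
$$
The restriction maps give $G$-maps $M\to I_x\to I_{(x,t)}$ for $t\in\P^1(\ol k)$.

Apply Theorem 2.5 to the fibre of $S^{(i+1)}\to S^{(i)}$ at $x$, and restrict to the fixed field of $G(x)$, which is Hilbertian. The generic point of the fibre has dimension $\dim s+1$, and all fields $k'(T)$ are Hilbertian. So the induction hypothesis supplies the assumption of Proposition 1.6 (b). By that proposition and Lemma 1.3 (c), the map
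$$
\prod_t\Sh(G,I_{(x,t)})=\Sh\Big(G,\bigoplus_tI_{(x,t)}\Big)\longrightarrow\Sh(G,I_x)\leqno(3.2)
$$
is surjective, where $t$ runs through representatives of the $G(x)$-orbits in $\P^1(\ol k)$.

Suppose that $\Sh(G,M)\neq0$. Then $\Sh(G,M)\to\Sh(G,B)$ is non-zero for some finite submodule $B$. For each $x$, the map $B\to I_{(x,t)}$ is zero for all but finitely many $t$. By (3.2) we can therefore choose $t_1,t_2,\ldots$ successively so that, with $x_i=(t_1,\ldots,t_i)$, all the maps
$$
\Sh(G,I_{x_i})\longrightarrow\Sh(G,B)
$$
are non-zero.

In particular $M(F,x_i)\neq0$, so the local ring of $S^{(i)}$ at $x_i$ maps to $F$. Its images form an increasing sequence of local rings, each dominating the previous one. Their union $R$ contains $u$ or $u^{-1}$ for every $u\in F^\times$, so it is a valuation ring of $F/K$. Its residue field is algebraic over $k(s)$. By Abhyankar's inequality, the value group $\Gamma$ has rational rank at most $e$, so $\Gamma/n\Gamma$ is free of rank at most $e$ over $\L$. Let $F^{sh}$ be the fraction field of the strict Henselization of $R$. Its absolute Galois group is an extension of $\Hom(\Gamma,\Z_\ell(1))$ by a group of order prime to $\ell$. (For these facts see \cite[\S\S3.4 and 5.3]{EP}.) Hence
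$$
\varinjlim_iM(F,x_i)=H^e(F^{sh},\L(e))\cong\textstyle\bigwedge^e_\L(\Gamma/n\Gamma),
$$
the isomorphism being given by cup products of Kummer classes.

This group is either zero or free of rank one, and in the second case it is generated by the image of a class $\theta\in H^e(F,\L(e))$. The image of $\theta$ in $M(F,x_i)$ is then $G(x_i)$-invariant and of order $n$. As $B$ is finite, for large $i$ its image in $M(F,x_i)$ is zero or lies in the trivial submodule $\L\theta\cong\L$. So $B\to I_{x_i}$ factors through $\Ind_{G(x_i)}^G\L$, which contradicts Lemma 1.3 (c).

\st{Corollary 3.3} If $K$ is finite or countable Hilbertian, then (2.4) induces an exact sequence
$$
0\to M(F,s)_{G_s}\to\bigoplus_{t\in P\ \mathrm{closed}}M(F,t)_{G_t}\to M(F,\eta)_{G_\eta}\to0.
$$

\st{Proof} By Theorem 2.5 this is the sequence $0\to M_{G_s}\to E_\Pi\to N_\Pi\to0$, so only injectivity is in question. The field $k(s)$ is finite or Hilbertian, and $\Sh(\Pi,N)=0$ by Theorem 3.1 at $\eta$. So Proposition 1.6 (a) applies.

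\sect{\S 4 The homology of the complex of coinvariants}

In this section we prove Theorem 0.3. Let $K$ be finite or countable Hilbertian. By topological invariance of the \'etale site we may assume that $K$ is perfect.

Let $S$ be proper over $K$, and let $\cE$ be a sheaf on $S$ which vanishes at all points of dimension $>p$. Then
$$
H^{2p}(\ol S,\cE)_{G_K}=\bigoplus_{s\in S_p}\cE_{\ol s}(-p)_{G_s}.\leqno(4.1)
$$
Indeed, by a limit argument we may take $\cE$ constructible. Then (4.1) is the usual formula for $H^{2p}_c$ of a locally constant sheaf on a smooth variety of dimension $p$.

By (2.1) this applies to the cohomology sheaves of $Q=Q(F/S)$. The differentials $d_2$ of the hypercohomology spectral sequence make the groups
$$
L^p(F/S)=H^{2p}(\ol S,\cH^{-p}Q)_{G_K}=\bigoplus_{s\in S_p}M(F,s)_{G_s}
$$
into a complex $L^\bullet(F/S)$, which is functorial in $Q$. If $f$ factors through a morphism $g:S'\to S$ of proper varieties, then $g^*Q(F/S)\to Q(F/S')$ induces a map of complexes $g^*:L^\bullet(F/S)\to L^\bullet(F/S')$. These maps are compatible with composition.

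\st{Proposition 4.2} For every proper $S$ and every $f:\Spec F\to S$, the map
$$
H^d(F\otimes_K\ol K,\L(d))_{G_K}=L^\bullet(F/\Spec K)\longrightarrow L^\bullet(F/S)
$$
is a quasi-isomorphism.

\st{Proof} For a closed immersion $g$, the map $g^*$ is an isomorphism. We show next that $\pi^*$ is a quasi-isomorphism for $\pi:S'=S\times\P^1\to S$. The three sheaves in (2.3) vanish at points of dimension $>p$. Applying $H^{2p}(\ol S,-)_{G_K}$ to them gives a sequence
$$
0\to L^p(F/S)\stackrel{\rho}{\to}V^p\stackrel{\delta}{\to}W^p\to0,
$$
which is exact by (4.1) and Corollary 3.3. The edge maps of the Leray spectral sequence for $\cH^{-p}Q'$ give a second sequence
$$
0\to V^p\to L^p(F/S')\to W^{p-1}\to0.
$$
It is also exact. In fact, under (4.1) it separates the points of $S'_p$ into the closed points of the fibres over $S_p$ and the generic points of the fibres over $S_{p-1}$.

By construction, $\pi^*$ is $\rho$ followed by $V^p\to L^p(F/S')$. The composition $V^p\to L^p(F/S')\to L^{p+1}(F/S')\to W^p$ is $\pm\delta$, since both are induced by the boundary morphism $\cH^{-p}Q'\to\cH^{-p-1}Q'[2]$. So $\pi^*$ is injective. In its cokernel, the differential maps the subgroup $V^p/\mathrm{im}\,\rho$ in degree $p$ isomorphically onto the quotient $W^p$ in degree $p+1$. Hence every cocycle of the cokernel is cohomologous to one in $V^p/\mathrm{im}\,\rho$, and that one is zero. Thus the cokernel is exact.

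For the proposition we may now assume that $S$ is integral and $f$ is dominant. Cover $S$ by finitely many affine open sets $U$, and let $u_1,\ldots,u_j\in K(S)$ include generators of all the $K$-algebras $\cO(U)$. Let $Y\subset(\P^1)^j$ be the closure of the image of $\Spec F$ under these functions. Then $K(Y)=K(S)$, and we claim that the rational map from $Y$ to $S$ is a morphism. For $y\in Y$, choose a valuation ring $R$ of $K(S)$ dominating $\cO_{Y,y}$. As $S$ is proper, $R$ contains some $\cO(U)$. The chosen generators of $\cO(U)$ then cannot take the value $\infty$ at $y$. So $\cO(U)\subset\cO_{Y,y}$, which proves the claim.

Thus $Y$ is closed in $(\P^1)^j$ and, as a graph, in $S\times(\P^1)^j$. By the cases already treated, both $Y\to\Spec K$ and $Y\to S$ induce quasi-isomorphisms. Hence so does $S\to\Spec K$.

\medskip
Now let $X$ be smooth and connected of dimension $d$. Filter an injective resolution of $\L(d)[2d]$ by the dimension of supports. By purity the graded pieces are $Q_a[a]$, where
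$$
Q_a=\bigoplus_{x\in X_a}Q(k(x)/X).
$$
The boundary morphisms form a complex
$$
Q_d\to Q_{d-1}\to\cdots\to Q_0\leqno(4.3)
$$
of objects of the derived category. Its cohomology groups over a pro-\'etale $X$-scheme form the rows of the Bloch--Ogus spectral sequence of that scheme. In particular, up to signs, $C^{0,0}(\ol X)=H^0(\ol X,Q_\bullet)$ and $C^{2,1}(X)=H^2(X,Q_\bullet(1))$.

For a morphism $X\to S$ and $s\in S$, we get in the same way a complex $C_s(X)$ with terms
$$
\bigoplus_{x\in X_a}M(k(x),s)_{G_s}.
$$
It consists of the coinvariants of a Bloch--Ogus complex of $X\times_SS_{(\ol s)}$. For $s\in X$ we take $S=X$.

\st{Lemma 4.4} If $s\in X$ has codimension $c>0$, then $C_s(X)$ is exact.

\st{Proof} For $c=1$ the complex is the residue isomorphism $H^1(F^{sh},\L(1))\to\L$ of a strictly Henselian discrete valuation field $F^{sh}$. Let $c>1$, and use induction. The complex depends only on the Henselization of $\cO_{X,s}$. Since $K$ is perfect, this is isomorphic to the Henselization of $k(s)[T_1,\ldots,T_c]$ at the origin. So we may assume that $X=Y\times\P^1$ and $s=(y,0)$, where $Y$ is smooth and $y\in Y$ has codimension $c-1$. Corollary 3.3 for all points of $X$, together with the functoriality of (2.3), gives an exact sequence of complexes
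$$
0\to C_y(X)\to\bigoplus_tC_t(X)\to C_\eta(X)\to0.
$$
Here $t$ runs through the closed points of the fibre over $y$, one of which is $s$. The complex $C_\eta(X)$ is exact by induction, so it suffices to treat $C_y(X)$.

The points of $Y\times\infty$ give a subcomplex $C_y(Y)$, which is exact by induction. Filter the quotient by the dimension of the image $z\in Y$ of a point. Write $\Spec k(z)\times_YY_{(\ol y)}=\Spec R$, so that $R$ is a finite product of fields, and put $e=\dim z-\dim y$. The graded pieces are sums of the coinvariants of the residue maps
$$
H^{e+1}(R(T),\L(e+1))\longrightarrow\bigoplus_{w\in\mathbb A^1_R\ \mathrm{closed}}H^e(k(w),\L(e)).
$$
These are bijective by the localization sequence, because the cohomology of $\mathbb A^1_R$ is that of $R$, which vanishes in degrees $>e$ by (2.1).

\st{Proof of Theorem 0.3} Apply the functor $L^\bullet$ to (4.3). We obtain a bounded double complex with terms
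$$
\bigoplus_{x\in X_a}\ \bigoplus_{s\in X_p}M(k(x),s)_{G_s}
$$
in homological degree $a-p$. For fixed $a$ it is a resolution of the $a$-th term of $\ol C(X)$, by Proposition 4.2. So the total complex is quasi-isomorphic to $\ol C(X)$. For fixed $p$ it is $\bigoplus_{s\in X_p}C_s(X)$. This is exact for $p<d$ by Lemma 4.4, and for $p=d$ it is the single group $\L$, placed at $a=d$. So the total complex has homology $\L$ in degree $0$ and none elsewhere.

\sect{\S 5 The Hasse principles over global fields}

Let $K$ be a global field. For a place $v$, let $K_{(v)}$ be the separable closure of $K$ in $K_v$. It has the same absolute Galois group as $K_v$.

\st{Theorem 5.1} For a finitely generated extension $F/K$ of transcendence degree $d$, put $M=H^d(F\otimes_K\ol K,\L(d))$. There is an exact sequence
$$
0\to H^{d+2}(F,\L(d+1))\to\bigoplus_vH^{d+2}(F\otimes_KK_{(v)},\L(d+1))\to M_{G_K}\to0.
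$$

\st{Proof} For a finite $G_K$-module $B$, Poitou--Tate duality \cite[\S8.6]{NSW} gives an exact sequence
$$
H^2(K,B(1))\to\bigoplus_vH^2(K_v,B(1))\to B_{G_K}\to0.
$$
The kernel of its first map is dual to the group of everywhere locally trivial classes in $H^1(K,B^\vee)$. By Chebotarev's theorem and Lemma 1.3 (a), these classes lie in $\Sh(G_K,B)$. Pass to the limit over $B\subset M$. Since $\Sh(G_K,M)=0$ by Theorem 3.1, we get an exact sequence
$$
0\to H^2(K,M(1))\to\bigoplus_vH^2(K_v,M(1))\to M_{G_K}\to0.\leqno(5.2)
$$

The complex of $G_K$-modules $A=Q(F/\Spec K)(1)$ lies in degrees $\le0$ and has $\cH^0A=M(1)$. We have to show that (5.2) remains exact with $A$ in place of $M(1)$. Put $A'=\tau_{<0}A$, and compare the exact sequence
$$
H^1(K,M(1))\to H^2(K,A')\to H^2(K,A)\stackrel{\epsilon}{\to}H^2(K,M(1))\to H^3(K,A')
$$
with its analogues over the $K_v$, with maps $\epsilon_v$. If $v$ is not real, then $H^i(K_v,A')=0$ for $i\ge2$, so $\epsilon_v$ is bijective. Hence $H^2(K,A)$ maps into the direct sum. Moreover, for a finite place $v$ the group $H^2(K_v,A)=M_{G_{K_v}}$ already maps onto $M_{G_K}$.

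For any module $B$, the map $H^i(K,B)\to\bigoplus_{v\ \mathrm{real}}H^i(K_v,B)$ is bijective for $i\ge3$ and surjective for $i=1,2$ \cite[\S\S8.6 and 9.2]{NSW}. By d\'evissage, $H^i(K,A')\to\bigoplus_vH^i(K_v,A')$ is bijective for $i\ge2$. The case $i=2$, with the surjectivity on $H^1$, shows that $\ker\epsilon\cong\bigoplus_v\ker\epsilon_v$. The case $i=3$ shows that a class lies in the image of $\epsilon$ if its localizations lie in the images of the $\epsilon_v$. So exactness at the first two terms follows from (5.2).

\medskip
It remains to pass from $K_{(v)}$ to $K_v$. In the next proposition, the argument for injectivity is Colliot-Th\'el\`ene's (see \cite[Theorem 2.13]{Ja1}). The quasi-isomorphism is Jannsen's rigidity theorem \cite{Ja2}, proved by Suslin's method \cite{Su}.

\st{Proposition 5.3} For a variety $X$ over $k=K_{(v)}$, the map $C^{2,1}(X)\to C^{2,1}(X\times_kK_v)$ is an injective quasi-isomorphism.

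\st{Proof} The extension $K_v/k$ is separable, so it is a union of function fields of varieties \'etale over affine spaces. We use the following remark. Let $L\supset k$ be a subfield which is separably closed in $K_v$, and let $U$ be \'etale over $\mathbb A^j_L$. Then $U(L)$ is dense in $U(K_v)$. Indeed, $U(K_v)\to K_v^j$ is a local homeomorphism, and the points above the dense subset $k^j$ are $L$-rational.

Let $V$ be an integral $k$-variety, and suppose that a cohomology class on $V$ vanishes at the generic point of $V\times_kK_v$. Then it vanishes on a non-empty open set $W\subset V\times U$, for some $U$ as above over $k$ with $k(U)\subset K_v$. The image of $W$ in $U$ is open and has a $K_v$-point, hence a $k$-point. The fibre of $W$ over that point is a non-empty open subset of $V$ on which the class vanishes. This proves injectivity.

For fields $L\supset k$ put $h(L)=H_a(C^{2,1}(X\times_kL))$. This functor commutes with filtered unions, and it is a graded piece of a cycle module \cite[\S7]{Ro}. Thus a class $\alpha\in h(L(U))$ on a smooth affine curve $U$ over $L$ is unramified after shrinking $U$. It then has values $\alpha(x)\in h(L(x))$ at closed points, compatible with extension of $L$. The reciprocity law gives $\sum_x\mathrm{ord}_x(g)\,\mathrm{Cor}\,\alpha(x)=0$ for every rational function $g$ equal to $1$ on the boundary of $U$ in its regular compactification. So for $x,x'\in U(L)$ the difference $\alpha(x)-\alpha(x')$ depends only on the class of $x-x'$ in $J(L)/n$, where $J$ is the generalized Jacobian. Multiplication by $n$ on $J$ is \'etale, so for $L=K_v$ the subgroup $nJ(K_v)$ is open. Hence $\alpha(x)$ is locally constant on $U(K_v)$.

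By separability, each finite subset of $K_v$ lies in the top of a tower $k=L_0\subset\cdots\subset L_j$, where $L_i$ is the separable closure in $K_v$ of a simple transcendental extension of $L_{i-1}$. The field $L_i$ is a union of function fields of curves $U$ \'etale over $\mathbb A^1_{L_{i-1}}$. Each such $U$ has a tautological point $\xi\in U(K_v)$, and $L_{i-1}$-points $x$ arbitrarily close to $\xi$. Evaluation at $x$ shows that $h(L_{i-1})\to h(L_i)$ is injective. For $\alpha$ unramified on $U$, its image in $h(K_v)$ is $\alpha(\xi)=\alpha(x)$, which comes from $h(L_{i-1})$. By induction along the towers, $h(k)\to h(K_v)$ is bijective.

\st{Proof of Theorems 0.1 and 0.2} Theorem 0.1 follows from Theorem 5.1 and the injectivity in Proposition 5.3, applied to $V\times_KK_{(v)}$.

The maps in Theorem 5.1 are functorial in the complex $A$, so they commute with the differentials of (4.3). Summing over the points of $X$, we obtain an exact sequence of complexes
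$$
0\to C^{2,1}(X)\to\bigoplus_vC^{2,1}(X\times_KK_{(v)})\to\ol C(X)\to0.
$$
By Proposition 5.3, the restriction map in Theorem 0.2 is therefore injective, and its cokernel $C'(X)$ is quasi-isomorphic to $\ol C(X)$. Global fields are countable and Hilbertian, so Theorem 0.3 completes the proof.

\end{document}
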